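\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs}

\newcommand\calA{\mathcal{A}}
\newcommand\calB{\mathcal{B}}
\newcommand\calC{\mathcal{C}}
\newcommand\scrF{\mathscr{F}}
\newcommand\scrO{\mathscr{O}}
\newcommand\ints{\mathbb{Z}}
\newcommand\bbP{\mathbb{P}}
\newcommand\Hc{\check H}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\TR{TR}
\DeclareMathOperator\THH{THH}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\trd{trd}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\tp{top}
\DeclareMathOperator\Can{Can}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

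\title{Frobenius splitting is a derived invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given two derived equivalent smooth projective varieties of characteristic $p>0$, we prove that if one is Frobenius split then so is the other. More precisely, they have the same quasi-$F$-split height, and their $\ints$-graded canonical rings are isomorphic compatibly with the Cartier operators. There is no restriction on $p$ or on the dimension. Both statements hold for derived categories twisted by Azumaya algebras and for Gorenstein varieties, and the statement on heights also holds for normal Cohen--Macaulay varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$. By the work of Bondal and Orlov \cite{bondal-orlov, orlov}, the derived category of $X$ determines $n$ and the graded ring
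\[ \Can(X) := \bigoplus_{m \in \ints} H^0(X, \omega_X^m). \]
If $k$ has characteristic $p>0$, this ring carries an additional structure. The Cartier operator $F_*\omega_X \to \omega_X$ induces $p^{-1}$-linear maps
\[ C : H^0(X, \omega_X^{1+pm}) \to H^0(X, \omega_X^{1+m}). \]
The map for $m=-1$ is nonzero exactly when $\scrO_X \to F_*\scrO_X$ has an $\scrO_X$-linear retraction, that is, when $X$ is \emph{Frobenius split} in the sense of Mehta and Ramanathan \cite{mehta-ram}. This condition implies Kodaira vanishing and liftability modulo $p^2$. Yobuko \cite{yobuko} refined it to a numerical invariant, the \emph{quasi-$F$-split height}, by asking for the least $r$ such that the restriction $W_r\scrO_X \to \scrO_X$ extends linearly along Frobenius to $F_*W_r\scrO_X$. The Frobenius split varieties are those of height one.

It is natural to ask whether the derived category also determines these invariants. The answer is known at two extremes. If $\omega_X$ or $\omega_X^{-1}$ is big, Kawamata's argument \cite{kawamata} shows that a derived equivalent variety is isomorphic to $X$ in codimension one, which suffices. If $X$ is Calabi--Yau, its height is the height of its Artin--Mazur formal group \cite{yobuko}. Antieau and Bragg \cite{antieau-bragg} showed that the latter is a derived invariant, by recovering Witt vector cohomology from topological Hochschild homology.

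However, neither method covers the general case, for which we know of no previous answer. Derived equivalent varieties need not be birational. Also, the topological Hochschild homology of $X$ does not detect whether $X$ is Frobenius split, even for rational surfaces (Example \ref{ex:surfaces}). Some caution is needed in any case, since Addington and Bragg \cite{addington-bragg} found that the Hodge numbers are not derived invariants in characteristic $p$.

In this paper we answer the question in general. By a \emph{twisted variety} we mean a pair $(X,\calA)$, where $X$ is an integral projective $k$-scheme which is Cohen--Macaulay and is Gorenstein in codimension one, and $\calA$ is an Azumaya algebra on $X$. Two twisted varieties are \emph{derived equivalent} if their dg categories of perfect complexes are quasi-equivalent over $k$. For smooth varieties it is enough to have a $k$-linear exact equivalence of the triangulated categories, since this is a Fourier--Mukai transform \cite{orlov, canonaco-stellari}.

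\begin{theorem}
\label{thm:height}
Let $(X,\calA)$ and $(Y,\calA')$ be derived equivalent twisted varieties over an algebraically closed field of characteristic $p>0$. Then $X$ and $Y$ have the same quasi-$F$-split height. In particular, $X$ is Frobenius split if and only if $Y$ is.
\end{theorem}

\begin{theorem}
\label{thm:cartier}
If in addition $X$ and $Y$ are Gorenstein, there is an isomorphism of graded $k$-algebras $\Can(X) \simeq \Can(Y)$ which commutes with the Cartier operators.
\end{theorem}

The second theorem gives a bijection between the Frobenius splittings of $X$ and those of $Y$. It also shows that the Frobenius stable plurigenera are derived invariants, and hence so is the Frobenius stable Kodaira dimension of Hacon and Patakfalvi \cite{hacon-pat}.

Here is an outline of the argument for smooth $X$. By Serre duality, $X$ is Frobenius split if and only if the map $H^n(X,\omega_X) \to H^n(X,\omega_X^p)$ induced by the $p$th power is nonzero. This map changes the line bundle, but it becomes an ordinary Frobenius endomorphism once we replace $\scrO_X$ by the graded algebra $B = \bigoplus_m \omega_X^m$. Since tensoring with $\omega_X$ is a shift of the Serre functor, a derived equivalence extends to the categories of $B$-modules. We then recover $H^n(X, W_rB)$, with its Frobenius, as the lowest homotopy group of the spectrum $\TR^r$ of this larger category.

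The use of the lowest homotopy group follows \cite{antieau-bragg}, which treats the case $B = \scrO_X$ and also considers Brauer classes. The passage from $\scrO_X$ to $B$ is an instance of Keller's Calabi--Yau completion \cite{keller}. Our use of it is related to the theory of $\TR$ with coefficients of Lindenstrauss and McCarthy \cite{lind-mcc}, which we will not need.

Section 2 computes the lowest homotopy group of $\TR^r$ for a sheaf of algebras. The computation only sees the complement of a closed subset of codimension two, and this is what allows non-Gorenstein singularities. Section 3 extends a derived equivalence to the graded algebras. Section 4 deduces the two theorems.

\section{Witt Vector Cohomology in Top Degree}

Throughout, $k$ is algebraically closed of characteristic $p>0$. Categories are $k$-linear stable $\infty$-categories, or equivalently pretriangulated dg categories, and tensor products of complexes are derived. A complex is \emph{connective} if it has no cohomology in positive degrees. If $\calB$ is a quasi-coherent sheaf of dg algebras on a variety $X$, we write $D(X,\calB)$ for the category of $\calB$-modules with quasi-coherent cohomology and $\Perf(X,\calB)$ for its compact objects.

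\subsection{Basics}

We will use the following properties of the spectra $\TR^r = \THH^{C_{p^{r-1}}}$, for $r \geq 1$.

\begin{enumerate}
\item[(T1)] $\TR^r$ is a functor on small stable categories. It is invariant under Morita equivalence and takes sequences which are exact up to direct summands to cofiber sequences \cite{blumberg-mandell}.
\item[(T2)] There are natural maps $R, F : \TR^{r+1} \to \TR^r$ and $V : \TR^r \to \TR^{r+1}$. For an associative ring $A$, the spectrum $\TR^r(A)$ is connective, $\pi_0\TR^1(A) = A/[A,A]$, and the fundamental cofiber sequence gives an exact sequence
\[ A/[A,A] \overset{V^r}\longrightarrow \pi_0\TR^{r+1}(A) \overset{R}\longrightarrow \pi_0\TR^r(A) \to 0. \]
The spectrum $\TR^r(A)$ is also connective for a connective dg algebra $A$ \cite{hess-madsen}.
\item[(T3)] For a commutative ring $B$, there are natural isomorphisms $\pi_0\TR^r(B) \simeq W_r(B)$ compatible with $R$, $F$ and $V$ \cite{hess-madsen}.
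\end{enumerate}

By Thomason's argument \cite{thomason}, (T1) implies that $U \mapsto \TR^r(\Perf(U,\calB))$ has the Mayer--Vietoris property on open subsets of $X$. Indeed, for $Z \subseteq U$ closed, the category of $\calB$-modules supported on $Z$ depends only on a neighborhood of $Z$. It is generated by the compact objects $\calB \otimes G$, with $G$ a perfect complex supported on $Z$. Hence by \cite{neeman} the sequence
\[ \Perf_Z(U,\calB) \to \Perf(U,\calB) \to \Perf(U \setminus Z,\calB) \]
is exact up to direct summands.

We will also use the action of the center. Let $Z(\calC)$ be the ring of homotopy classes of $k$-linear endomorphisms of the identity functor of $\calC$. An element $\sigma \in Z(\calC)$ defines a functor $\calC \otimes_k \Perf(k[z]) \to \calC$ sending $z$ to $\sigma$. The product with $z \in \pi_0\THH(k[z])$ therefore gives an endomorphism of $\pi_*\THH(\calC)$. This construction commutes with equivalences and with restriction to open subsets. For a central element of a ring $A$, it gives multiplication on $A/[A,A]$.

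\subsection{Azumaya Algebras}

\begin{lemma}
\label{lemma:azumaya}
Let $A$ be an Azumaya algebra over a commutative $k$-algebra $B$. There are isomorphisms
\[ \trd : \pi_0\TR^r(A) \overset{\sim}\to W_r(B), \]
natural in the pair $(B,A)$ and compatible with $R$, $F$ and $V$.
\end{lemma}

\begin{proof}
Choose a faithfully flat $B$-algebra $B'$ and a splitting module for $A \otimes_B B'$. By (T1) and (T3), this module gives an isomorphism $\pi_0\TR^r(A \otimes_B B') \simeq W_r(B')$. Two splitting modules differ by an invertible $B'$-module. Tensoring with such a module is Zariski locally isomorphic to the identity functor, so it acts trivially on $W_r(B')$. Thus the isomorphism does not depend on the splitting module.

Applying the same remark over $B' \otimes_B B'$, we see that the map $\pi_0\TR^r(A) \to W_r(B')$ lands in the equalizer of the two maps to $W_r(B' \otimes_B B')$. This equalizer is $W_r(B)$, which defines $\trd$ with the stated compatibilities.

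For $r=1$ the map $\trd$ is the reduced trace $A/[A,A] \to B$. It is an isomorphism because it becomes one over $B'$. The general case follows by induction from the diagram with exact rows
\[
\begin{CD}
@. A/[A,A] @>V^r>> \pi_0\TR^{r+1}(A) @>R>> \pi_0\TR^r(A) @>>> 0 \\
@. @VVV @VVV @VVV \\
0 @>>> B @>V^r>> W_{r+1}(B) @>R>> W_r(B) @>>> 0.
\end{CD}
\]
\end{proof}

\subsection{The Lowest Homotopy Group}

Let $(X,\calA)$ be a twisted variety of dimension $n \geq 1$, and let $X_0$ be the Gorenstein locus of $X$. Its complement has codimension at least two. By prime avoidance, we can therefore find sections $s_0,\ldots,s_n$ of an ample line bundle which have no common zero, and such that $s_0$ and $s_1$ vanish on $X \setminus X_0$. Fix such sections, and put
\[ U_i := \{ s_i \neq 0 \}, \qquad V_i := \bigcap_{j \neq i} U_j, \qquad U_* := \bigcap_j U_j. \]
These are affine open sets. Each $V_i$ lies in $U_0$ or in $U_1$, and hence in $X_0$.

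\begin{definition}
For a sheaf of abelian groups $\scrF$ on $X_0$, we let
\[ \Hc(\scrF) := \coker\Bigl( \bigoplus_{i=0}^n \scrF(V_i) \to \scrF(U_*) \Bigr). \]
\end{definition}

This is the top \v{C}ech cohomology group of the cover. Thus $\Hc(\scrF|_{X_0}) = H^n(X,\scrF)$ for every quasi-coherent sheaf $\scrF$ on $X$. Also, $\Hc$ is right exact on sequences which are right exact on sections over affine open sets.

\begin{proposition}
\label{prop:lowest}
Let $\calB$ be a connective quasi-coherent sheaf of dg $\scrO_X$-algebras. Suppose that $\calB|_{X_0} \simeq \calA \otimes B$, where $B$ is a quasi-coherent sheaf of commutative algebras on $X_0$ placed in cohomological degree zero. Then there are isomorphisms
\[ \pi_{-n}\TR^r(\Perf(X,\calB)) \simeq \Hc(W_rB), \]
natural in $(\calB,B)$ and compatible with $R$, $F$ and $V$.
\end{proposition}

\begin{proof}
For nonempty $I \subseteq \{0,\ldots,n\}$, let $U_I := \bigcap_{i \in I} U_i$. By the Mayer--Vietoris property, $\TR^r(\Perf(X,\calB))$ is the homotopy limit of the spectra $\TR^r(\calB(U_I))$. This gives a spectral sequence
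\[ E_1^{s,t} = \bigoplus_{|I| = s+1} \pi_t\TR^r(\calB(U_I)) \ \Longrightarrow\ \pi_{t-s}\TR^r(\Perf(X,\calB)), \]
whose first differential is the \v{C}ech differential. We have $0 \leq s \leq n$, and $t \geq 0$ by (T2).

The only term with $t-s=-n$ is therefore $E^{n,0}$. No differential leaves it. For $j \geq 2$, the differential $d_j$ into it comes from $E_j^{n-j,1-j} = 0$. Hence $\pi_{-n} = E_2^{n,0}$.

This group only involves the sets $V_i$ and $U_*$. These lie in $X_0$, so over them $\calB$ is an Azumaya algebra over $B$. Lemma \ref{lemma:azumaya} now identifies $E_2^{n,0}$ with $\Hc(W_rB)$.
\end{proof}

\section{The Canonical Algebra}

\subsection{Extending an Equivalence}

Let $(X,\calA)$ be a twisted variety of dimension $n$, with dualizing sheaf $\omega_X$. Serre duality gives a natural equivalence
\[ \RHom_\calA(P, Q \otimes \omega_X[n]) \simeq \RHom_\calA(Q,P)^\vee \]
for $P, Q \in \Perf(X,\calA)$. This formula characterizes the functor $S_X := (\,\cdot\,) \otimes \omega_X[n]$ among the colimit preserving endofunctors of $D(X,\calA)$. A derived equivalence extends to an equivalence $\Phi : D(X,\calA) \to D(Y,\calA')$, and it follows that $\Phi \circ S_X \simeq S_Y \circ \Phi$ as $k$-linear functors.

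\begin{lemma}
\label{lemma:dim}
Derived equivalent twisted varieties have the same dimension.
\end{lemma}

\begin{proof}
For a nonzero complex $E$ which is bounded above, let $\tp E$ be the largest degree in which it has cohomology. Choose a finite map $g : X \to \bbP^n$, and let $G := \calA \otimes \bigoplus_{i=0}^n g^*\scrO(i)$. Then
\[ \RHom_\calA(G,E) = \bigoplus_{i=0}^n R\Gamma(\bbP^n, g_*E(-i)). \]
By Beilinson's resolution of the diagonal, $g_*E$ is an iterated extension of the complexes $R\Gamma(\bbP^n, g_*E(-i)) \otimes \Omega^i(i)[i]$. Hence $G$ is a compact generator, and
\[ \tp E \leq \tp \RHom_\calA(G,E) \leq \tp E + n. \]
Since $\tp \omega_X^{\otimes m} = 0$ for $m \geq 0$, we get
\[ \tp \RHom_\calA(G, S_X^m G) = -mn + O(1) \qquad (m \to \infty). \]
Any two compact generators are obtained from each other by finitely many shifts, cones and direct summands. So this estimate holds for every compact generator, and $n$ depends only on the category.
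\end{proof}

The theorems are trivial in dimension zero, so from now on we assume $n \geq 1$.

\begin{definition}
The \emph{canonical algebra} of $(X,\calA)$ is
\[ \calB_X^+ := \calA \otimes \bigoplus_{m \geq 0} \omega_X^{\otimes m}, \]
where the second factor is the derived tensor algebra of $\omega_X$ over $\scrO_X$. We let $B_X^+ := \bigoplus_{m \geq 0} \omega_{X_0}^m$. If $X$ is Gorenstein, we also put $B_X^\pm := \bigoplus_{m \in \ints} \omega_X^m$ and $\calB_X^\pm := \calA \otimes B_X^\pm$. We call $m$ the \emph{weight}, and for $t \in k^*$ we let $\rho_t$ be the automorphism which multiplies weight $m$ by $t^m$.
\end{definition}

The tensor algebra of an invertible sheaf is commutative. Thus Proposition \ref{prop:lowest} applies to both pairs $(\calB_X^+,B_X^+)$ and $(\calB_X^\pm,B_X^\pm)$.

For the rest of this section, $(X,\calA)$ and $(Y,\calA')$ are derived equivalent twisted varieties. We omit the superscript when a statement holds for $+$, and also holds for $\pm$ if both varieties are Gorenstein.

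\begin{proposition}
\label{prop:extend}
There is a $k$-linear equivalence $\Psi : \Perf(X,\calB_X) \to \Perf(Y,\calB_Y)$ which, for each $t \in k^*$, commutes up to isomorphism with the functors induced by $\rho_t$.
\end{proposition}

\begin{proof}
Let $N_X := S_X[-n]$ be the functor of tensoring with $\omega_X$. By Lemma \ref{lemma:dim}, there is an isomorphism $\epsilon : N_Y \circ \Phi \simeq \Phi \circ N_X$.

The tensor algebra is the free associative algebra on $\omega_X$. Hence $D(X,\calB_X^+)$ is the category of pairs $(P,f)$, where $P \in D(X,\calA)$ and $f : N_XP \to P$ is a morphism. The functor
\[ (P,f) \mapsto (\Phi P,\ \Phi(f) \circ \epsilon_P) \]
is an equivalence from this category to the corresponding one for $Y$.

In the Gorenstein case, $D(X,\calB_X^\pm)$ is the full subcategory of pairs for which $f$ is an isomorphism, and the equivalence preserves this condition. Restriction of scalars along $\rho_t$ sends $(P,f)$ to $(P,tf)$. It commutes with the equivalence because $\Phi$ is $k$-linear. We obtain $\Psi$ by passing to compact objects.
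\end{proof}

\subsection{The Comparison Isomorphism}

For a commutative algebra $B$ of characteristic $p$, let $\varphi$ be the endomorphism of $W_rB$ induced by the $p$th power map of $B$. Then $F = \varphi \circ R$ as maps $W_{r+1}B \to W_rB$.

\begin{theorem}
\label{thm:compare}
There are isomorphisms of abelian groups
\[ \eta_r : \Hc(W_rB_X) \overset{\sim}\to \Hc(W_rB_Y) \qquad (r \geq 1) \]
with the following properties.
\begin{enumerate}
\item They commute with $R$, $V$ and $\varphi$.
\item The map $\eta_1$ is $k$-linear and preserves weights.
\item In the case $\pm$, there is an isomorphism of graded $k$-algebras $\theta : \Can(X) \to \Can(Y)$ such that $\eta_1(\sigma u) = \theta(\sigma)\eta_1(u)$ for all $\sigma$ and $u$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply $\pi_{-n}\TR^r$ to $\Psi$ and use Proposition \ref{prop:lowest} on both sides. This gives isomorphisms $\eta_r$ commuting with $R$, $F$ and $V$. The map $R : \Hc(W_{r+1}B_X) \to \Hc(W_rB_X)$ is surjective, so the identity $F = \varphi \circ R$ shows that they also commute with $\varphi$. This proves (1).

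The equivalence $\Psi$ induces an isomorphism $\theta$ of $k$-algebras between the centers of the two categories. The map $\eta_1$ is linear with respect to $\theta$, and in particular it is $k$-linear. By Proposition \ref{prop:extend}, it commutes with every $\rho_t$. Since $k$ is infinite, the characters $t \mapsto t^m$ are distinct, and (2) follows.

For (3), let $\pi : X^\times \to X$ be the relative spectrum of $B_X^\pm$, so that $D(X,\calB_X^\pm) = D(X^\times,\pi^*\calA)$. By derived Morita theory \cite{toen-dg, toen-az}, the colimit preserving endofunctors of this category are given by complexes of $\pi^*\calA$-bimodules on $X^\times \times X^\times$. The identity corresponds to $\pi^*\calA$, placed on the diagonal. Its endomorphisms of degree zero are the global sections of the center of $\pi^*\calA$. Hence the center of the category is
\[ \Gamma(X^\times,\scrO_{X^\times}) = \Can(X). \]
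Restricting to the sets $U_I$ shows that this ring acts on $\Hc(B_X^\pm)$ by multiplication. Finally, $\theta$ commutes with every $\rho_t$, so it preserves weights.
\end{proof}

\section{Frobenius Splitting}

\subsection{Heights}

The following definition is due to Yobuko \cite{yobuko} for $e=1$; see \cite{twy} for general $e$.

\begin{definition}
Let $r, e \geq 1$. We say that $X$ is \emph{$r$-quasi-$F^e$-split} if there is a $W_r\scrO_X$-linear map $\psi : F^e_*W_r\scrO_X \to \scrO_X$ such that $\psi \circ \varphi^e = R^{r-1}$. The \emph{quasi-$F$-split height} of $X$ is the least $r$ for which this holds with $e=1$, or $\infty$ if there is no such $r$.
\end{definition}

We now express this condition in terms of the groups of Theorem \ref{thm:compare}. The result is a form of the usual cohomological criterion for quasi-$F$-splitting; compare \cite{kttwyy}. Recall that the weight one part of $\Hc(B_X^+)$ is $H^n(X,\omega_X)$, which has dimension one.

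\begin{proposition}
\label{prop:criterion}
Let $(X,\calA)$ be a twisted variety. Let $u$ be a nonzero element of $H^n(X,\omega_X)$, and let $\tilde u \in \Hc(W_rB_X^+)$ satisfy $R^{r-1}\tilde u = u$. Then $X$ is $r$-quasi-$F^e$-split if and only if
\[ \varphi^e(\tilde u) \notin p\,\Hc(W_rB_X^+). \]
\end{proposition}

\begin{proof}
Write $B := B_X^+$ and $q := p^e$. The kernel of $R^{r-1}$ is the image of the Verschiebung, and $\varphi^e$ carries this into the multiples of $p$. Thus $\varphi^e$ induces a ring homomorphism $B \to W_rB/p$. By right exactness, $\Hc(W_rB/p) = \Hc(W_rB)/p$. So the condition in the statement says that $u$ has nonzero image in $\Hc(W_rB/p)$.

In the same way, $\varphi^e$ makes $Q := F^e_*(W_r\scrO_X/p)$ a coherent $\scrO_X$-algebra. A map $\psi$ as in the definition kills the multiples of $p$, so it is the same as an $\scrO_X$-linear retraction of $\scrO_X \to Q$. Since $\mathscr{H}om(\omega_X,\omega_X) = \scrO_X$, duality gives
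\[ \Hom(Q,\scrO_X) = \Hom(Q \otimes \omega_X,\omega_X) = H^n(X,Q \otimes \omega_X)^\vee, \]
where here the tensor product is underived. Evaluation at $1$ is dual to the map $H^n(X,\omega_X) \to H^n(X,Q \otimes \omega_X)$. Hence $X$ is $r$-quasi-$F^e$-split if and only if $u$ has nonzero image in $\Hc(Q \otimes \omega_X)$.

It remains to compare the two conditions. The grading of $B$ gives a decomposition
\[ W_rB = \bigoplus_{w \in p^{1-r}\ints} (W_rB)_w, \]
where $(W_rB)_w$ consists of the vectors $(b_0,\ldots,b_{r-1})$ with $b_i$ of weight $p^iw$. If $z$ is a local generator of $\omega_{X_0}$ and $m \geq 0$ is an integer, then $(W_rB)_m$ is the free $W_r\scrO_{X_0}$-module on $[z]^m$. Therefore $a \otimes z \mapsto a[z]^q$ defines an isomorphism
\[ (Q \otimes \omega_X)|_{X_0} \simeq (W_rB)_q/p. \]
It does not depend on $z$, because a function $f$ acts on $Q$ by $[f]^q$.

Since $\varphi^e[z] = [z]^q$, this isomorphism identifies the map $\omega_X \to Q \otimes \omega_X$ with the weight one part of $B \to W_rB/p$. As $(W_rB)_q/p$ is a direct summand of $W_rB/p$, the two conditions agree.
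\end{proof}

The next result contains Theorem \ref{thm:height} as the case $e=1$.

\begin{theorem}
Let $(X,\calA)$ and $(Y,\calA')$ be derived equivalent twisted varieties, and let $r,e \geq 1$. Then $X$ is $r$-quasi-$F^e$-split if and only if $Y$ is.
\end{theorem}

\begin{proof}
Choose $u$ and $\tilde u$ on $X$ as in Proposition \ref{prop:criterion}. By Theorem \ref{thm:compare}, $\eta_1(u)$ is a nonzero element of $H^n(Y,\omega_Y)$, and $\eta_r(\tilde u)$ is a lift of it. Moreover $\varphi^e\eta_r(\tilde u) = \eta_r\varphi^e(\tilde u)$. This element is divisible by $p$ if and only if $\varphi^e(\tilde u)$ is. The result follows from Proposition \ref{prop:criterion}, applied to both varieties.
\end{proof}

\subsection{The Cartier Operator}

Now let $X$ be Gorenstein, and let $\Tr_X : H^n(X,\omega_X) \to k$ be the trace. The Cartier operator $F_*\omega_X \to \omega_X$ is the map which corresponds under duality to the functional $\Tr_X^{1/p}$ on $H^n(X,F_*\omega_X)$. For smooth $X$ it is the classical operator. By the projection formula, the induced map on $\Can(X)$ satisfies
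\begin{equation}
\label{eqn:adjoint}
\Tr_X\bigl(C(\sigma)\,u\bigr)^p = \Tr_X\bigl(\sigma\,\varphi(u)\bigr)
\end{equation}
for $\sigma \in H^0(X,\omega_X^{1+pm})$ and $u \in H^n(X,\omega_X^{-m})$. By Serre duality, this identity determines $C(\sigma)$.

\begin{proof}[Proof of Theorem \ref{thm:cartier}]
Take $\eta := \eta_1$ and $\theta$ from the case $\pm$ of Theorem \ref{thm:compare}. On $H^n(X,\omega_X)$ we have $\Tr_Y \circ\, \eta = \lambda\Tr_X$ for some $\lambda \in k^*$. Compose both $\eta$ and $\theta$ with the maps induced by $\rho_{\lambda^{-1}}$. Since $\rho_{\lambda^{-1}}$ is an automorphism of graded $k$-algebras, this preserves their compatibility with weights, products and $\varphi$. Thus we may assume that $\lambda = 1$.

For $\sigma$ and $u$ as in \eqref{eqn:adjoint}, we now calculate
\begin{align*}
\Tr_Y\bigl(C(\theta\sigma)\,\eta u\bigr)^p
&= \Tr_Y\bigl(\theta\sigma \cdot \varphi(\eta u)\bigr)
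 = \Tr_Y\bigl(\eta(\sigma\,\varphi(u))\bigr) \\
&= \Tr_X\bigl(\sigma\,\varphi(u)\bigr)
 = \Tr_X\bigl(C(\sigma)\,u\bigr)^p
 = \Tr_Y\bigl(\theta(C\sigma)\,\eta u\bigr)^p.
\end{align*}
As $\eta u$ runs over all of $H^n(Y,\omega_Y^{-m})$, Serre duality gives $C(\theta\sigma) = \theta(C\sigma)$.
\end{proof}

Following Schwede \cite{schwede}, define the space of Frobenius stable sections
\[ S^0(X,\omega_X^m) := \bigcap_{e \geq 1} C^e\bigl(H^0(X,\omega_X^{1+p^e(m-1)})\bigr) \subseteq H^0(X,\omega_X^m). \]
Recall also that $X$ is \emph{globally $F$-regular} if for every effective Cartier divisor $D$, the map $\scrO_X \to F^e_*\scrO_X(D)$ splits for some $e \geq 1$.

\begin{corollary}
Let $(X,\calA)$ and $(Y,\calA')$ be derived equivalent Gorenstein twisted varieties, and let $\theta$ be as in Theorem \ref{thm:cartier}.
\begin{enumerate}
\item For every $m \in \ints$, $\theta$ maps $S^0(X,\omega_X^m)$ isomorphically onto $S^0(Y,\omega_Y^m)$.
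\item Let $\tau \in \Can(X)$ be nonzero and homogeneous, and let $D$ and $D'$ be the divisors of $\tau$ and $\theta(\tau)$. Then for every $e \geq 1$, $\theta$ induces a bijection between the splittings of $\scrO_X \to F^e_*\scrO_X(D)$ and those of $\scrO_Y \to F^e_*\scrO_Y(D')$.
\item $X$ is globally $F$-regular if and only if $Y$ is.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate. For (2), let $m$ be the weight of $\tau$. Duality for the finite map $F^e$ identifies $\Hom(F^e_*\scrO_X(D),\scrO_X)$ with $H^0(X,\omega_X^{1-p^e-m})$. A section $\sigma$ corresponds to a splitting if and only if $C^e(\sigma\tau) = 1$, and $\theta$ preserves this equation.

For (3), suppose that $X$ is globally $F$-regular. A splitting along an ample divisor $H$ gives a nonzero section of $\omega_X^{1-p^e}(-H)$, so $\omega_X^{-1}$ is big. Since $\Can(X) \simeq \Can(Y)$ and the dimensions agree, $\omega_Y^{-1}$ is also big. By Kodaira's lemma, every effective Cartier divisor $E$ on $Y$ then satisfies $E \leq D'$ for some $D'$ as in (2). The map $\scrO_Y \to F^e_*\scrO_Y(D')$ splits for some $e$ by (2). It factors through $F^e_*\scrO_Y(E)$, so $\scrO_Y \to F^e_*\scrO_Y(E)$ splits as well. The converse follows by symmetry.
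\end{proof}

We end by showing that the canonical algebra cannot be omitted from the argument.

\begin{example}
\label{ex:surfaces}
Let $X_1$ be a toric surface obtained from $\bbP^2$ by thirteen successive blowups at torus fixed points. Like every toric variety, it is Frobenius split.

Let $X_2$ be the blowup of $\bbP^2$ at thirteen distinct points of a smooth quartic, and let $\Gamma$ be the strict transform of the quartic. Then $\Gamma^2 = 3$ and $K_{X_2} \cdot \Gamma = 1$. Thus $\Gamma$ is nef and $H^0(X_2,\omega_{X_2}^{1-p}) = 0$, so $X_2$ is not Frobenius split.

Both surfaces have full exceptional collections of length sixteen. Hence $\TR^r(\Perf(X_i)) \simeq \TR^r(k)^{\oplus 16}$ for $i=1,2$ and all $r$, compatibly with $R$, $F$ and $V$.
\end{example}

\end{document}
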